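\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\proclaim#1{\vskip2mm\noindent{\bf #1}\begingroup\em}
\def\endproclaim{\endgroup\vskip2mm}
\def\sub#1{\vskip3mm\noindent{\bf #1}\par}
\def\R{{\bf R}}
\def\C{{\bf C}}

\begin{document}

\title{One measurement does not determine a source domain:\\
the Newtonian potential, the heat equation\\
and the inverse conductivity problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The determination of a domain from a single exterior measurement is considered.
The exterior inverse problem of potential theory is answered in the negative in every dimension $n\ge2$.
There are arbitrarily many distinct domains, each diffeomorphic to a ball and with real analytic boundary,
that satisfy one and the same quadrature identity with finitely many nodes and positive weights.
The construction also gives heat sources of unit strength with the same lateral data and different convex hulls in space time.
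A nonlinear version shows that the planar inverse conductivity problem with one measurement has no uniqueness
among smooth Jordan domains, for every contrast and every boundary voltage.

\noindent
AMS: 35R30, 31B20, 35R35, 80A23
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded smooth domain. Consider a heat source that occupies a set $D$ in space time:
$$
u_t=\triangle u+\rho\chi_D\ \ \mbox{in }\Omega\times\,]0,T[,\qquad u(\,\cdot\,,0)=0.
$$
Using the enclosure method, Ikehata \cite{I3} extracted the time at which the source appears from a single lateral measurement.
For $n=2$ he also obtained a formula for the support function of $D$, when $D$ is a union of cylinders over {\it polygons}.
The same restriction on the shape occurs in his earlier work on the stationary source problem \cite{I1}
and on the conductivity problem \cite{I2}. Whether it can be removed depends on the following question.

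\vskip2mm
{\bf\noindent Inverse Problem.}
Assume that the strength $\rho$ is known. Does one measurement {\it determine} $D$, or at least its convex hull?
\vskip2mm

Cavities have to be excluded, since a spherical shell has the same exterior potential as a ball.
A bounded domain $D$ is called {\it solid} if $\R^n\setminus\overline D$ is connected and $\partial D=\partial\overline D$.
The basic stationary case is the {\it exterior inverse problem of potential theory}:
if the Newtonian potentials of two solid domains $D_1$, $D_2$ of density one agree outside $D_1\cup D_2$, is $D_1=D_2$?
See Zalcman \cite{Z}, Isakov \cite{Is} and Gardiner-Sj\"odin \cite{GS}.

We recall the closest earlier work.

Novikov \cite{N} proved uniqueness in 1938 for domains that are star-shaped about a common point.
Shahgholian \cite{Sh} proved it when $D_1\cap D_2$ is convex, and Gardiner-Sj\"odin \cite{GS} when one of the two domains is convex.

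In the other direction, Sakai \cite{Sa} constructed two Jordan domains whose potentials agree near infinity.
The complement of their union is disconnected, and the potentials agree only on its unbounded component.
So this example does not settle the question above.

A special case is the uniqueness problem for quadrature domains, the class of domains introduced by Aharonov-Shapiro \cite{AS}.
It asks whether two different solid domains can satisfy the same quadrature identity;
see Gustafsson-Shapiro \cite{GSh} and Ameur-Helmer-Tellander \cite{AHT}.

For the heat equation, a source whose shape does not depend on time is determined by one measurement;
see for example \cite[Theorem 3]{IY}.

The nonlinear counterpart is the {\it inverse conductivity problem with one measurement}, in which $D$ is an inclusion of known conductivity.
Uniqueness holds for convex polyhedra far from the boundary (Friedman-Isakov \cite{FI}), for discs (Kang-Seo \cite{KS})
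and locally in the plane (Alessandrini-Isakov-Powell \cite{AIP}).
Alessandrini-Isakov \cite{AI} showed that non-uniqueness forces parts of the boundaries to be analytic.

To our knowledge the exterior inverse problem, the uniqueness problem for solid quadrature domains
and the conductivity problem for simply connected inclusions have remained open.
In this paper we answer all three in the negative, and we deduce non-uniqueness for the heat equation.
The construction has three steps.

$\bullet$ Make a small cavity in a ball and move the missing mass to the outer surface.
Two positions of the cavity give two bodies with the same exterior field, and their outer surfaces cross.

$\bullet$ Open each cavity by a thin tunnel whose mouth lies {\it under the surface of the other body}. Both bodies become solid.

$\bullet$ Each tunnel is compactly contained in the other body. Its effect can therefore be matched {\it exactly} by a small motion of the surface of that body.

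Our domains are far from convex. We make no claim about two domains that are star-shaped about different points,
and the conductivity problem is treated only in the plane.

\section{Statement of results}

By an {\it analytic ball} we mean a bounded domain with real analytic boundary whose closure is diffeomorphic to a closed ball.
Such a domain is solid. The integers $n\ge2$ and $M\ge2$ are arbitrary.

\sub{2.1. Stationary sources.}

\proclaim{Theorem 2.1.}
There exist analytic balls $D_1,\dots,D_M\subset\R^n$ with pairwise different convex hulls,
points $x_1,\dots,x_N\in D_1\cap\dots\cap D_M$ and a number $m>0$ such that
$$
\int_{D_j}h\,dx=m\sum_{l=1}^Nh(x_l)
\eqno(2.1)
$$
for every $j$ and every integrable harmonic function $h$ on $D_j$.
In particular, the Newtonian potentials of $D_i$ and $D_j$ (logarithmic if $n=2$) agree at every point outside $D_i\cup D_j$.
\endproclaim

The non-uniqueness is not special to the Laplacian or to constant density.

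\proclaim{Theorem 2.2.}
Let $L=\triangle+b\cdot\nabla+c$, where $b$, $c$ and $\rho>0$ are real analytic in a neighbourhood $O$ of $0\in\R^n$.
There exist analytic balls $D_1,\dots,D_M\Subset O$ that contain $0$ and have pairwise different convex hulls,
and functions $w_{ij}\in C^1(\R^n)$, such that
$$
Lw_{ij}=\rho\chi_{D_i}-\rho\chi_{D_j},\qquad w_{ij}=0\ \mbox{ outside }D_i\cup D_j.
\eqno(2.2)
$$
\endproclaim

\sub{2.2. Heat sources.}

\proclaim{Theorem 2.3.}
Let $x_0\in\Omega$ and $0\le T_0<T$. There exist open sets $Q_1,\dots,Q_M\subset\Omega\times\,]T_0,T[$
with pairwise different convex hulls and the following properties.

(i) For $T_0<t<T$ the section of $Q_j$ at time $t$ is an analytic ball. It shrinks to $x_0$ as $t\downarrow T_0$.

(ii) The solutions of
$$
\partial_tu_j=\triangle u_j+\chi_{Q_j}\ \mbox{ in }\Omega\times\,]0,T[,\qquad
\partial_nu_j=0\ \mbox{ on }\partial\Omega\times\,]0,T[,\qquad u_j(\,\cdot\,,0)=0
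$$
all coincide near $\partial\Omega\times\,]0,T[$.
\endproclaim

These sources satisfy the assumptions (A.1), (A.2) of \cite{I3}.
The proof shows that the support functions of any two of them differ at $(c\omega,-1)$ for some $\omega\in S^{n-1}$ and all small $c>0$.
These are the directions used in Theorem 2.2 of \cite{I3}.
Hence no formula can extend that theorem to all sources whose shape varies in time.

\sub{2.3. Inclusions.}

\proclaim{Theorem 2.4.}
Let $n=2$, $k>0$, $k\ne1$, and let $f\in H^{1/2}(\partial\Omega)$ be real and non constant.
There exist Jordan domains $D_1\ne D_2$ with $C^\infty$ boundaries, compactly contained in $\Omega$, such that the solutions of
$$
\nabla\cdot\big(1+(k-1)\chi_{D_j}\big)\nabla u_j=0\ \mbox{ in }\Omega,\qquad u_j=f\ \mbox{ on }\partial\Omega
$$
coincide near $\partial\Omega$. In particular $\partial_nu_1=\partial_nu_2$ on $\partial\Omega$.
\endproclaim

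\section{Moving a boundary}

Let $L$ and $\rho$ be as in Theorem 2.2. We dilate the variable and multiply $\rho$ by a constant.
We may then assume that $O\supset\{|x|\le3\}$, and that $b$, $c$, $\rho-1$ are as small as we please in $C^2$ on this ball.
Since $10-|x|^2$ is a positive strict supersolution, the maximum principle, Hopf's lemma and the unique solvability
of the Dirichlet problem hold in every smooth domain $U\subset\{|x|<2\}$.

For a signed measure $\nu$ with compact support in $U$, let $G\nu$ be the solution of $LG\nu=\nu$ in $U$ with zero boundary values. We set
$$
\|\nu\|=\sup\Big\{\Big|\int g\,d\nu\Big|\ :\ \|g\|_{C^1(\R^n)}\le1\Big\}.
$$

{\bf\noindent Definition 3.1.}
A signed measure $\mu$ with compact support in $U$ is a {\it core} of $U$ if $\rho\chi_U=\mu+LW$ for a function $W$ that vanishes outside $U$.
We call $W$ its {\it potential}.
\vskip2mm

Suppose that $\partial U$ is analytic. The Cauchy-Kovalevskaya theorem gives a solution $W^0$ of $LW^0=\rho$ near $\partial U$ with zero Cauchy data.
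Cutting off $W^0\chi_U$, we see that $U$ has a core.
By Holmgren's theorem the potential of any core equals $W^0\chi_U$ near $\partial U$.

Part (b) of the next lemma is a form of the classical local solvability of the inverse potential problem \cite{C,Is}.
Part (c) expresses the smoothing of a Hele-Shaw flow with injection; see \cite{GSh}.
We give a joint proof by a transformation of Legendre type, in the spirit of \cite{KN}.

\proclaim{Lemma 3.1.}
Let $U\Subset\{|x|<2\}$ be a smooth domain and $K\subset U$ a compact set.
To each measure $\nu$ on $K$ with $\|\nu\|$ small one can assign a smooth domain $U[\nu]$ and a smooth diffeomorphism
$\Phi_\nu:\overline U\to\overline{U[\nu]}$ with the following properties.

(a) $\Phi_\nu$ is the identity near $K$, $\Phi_0$ is the identity, and $\nu\mapsto\Phi_\nu\in C^1(\overline U)$ is continuous.
The boundary of $U[\nu]$ is the graph over $\partial U$, along the outer normal, of a function
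$$
\rho^{-1}\partial_nG\nu+o(\|\nu\|).
\eqno(3.1)
$$

(b) Let $\partial U$ be analytic, and let $\mu$ be a core of $U$ supported in $K$, with potential $W$.
Then $\partial U[\nu]$ is analytic and $\mu+\nu$ is a core of $U[\nu]$.
Its potential $W_\nu$ satisfies $W_\nu-W\to0$ in $C^1(\R^n)$ as $\nu\to0$ in $L^{2n}$.
If $W>0$ in $U$ and $\nu$ is small in $L^{2n}$, then $W_\nu>0$ in $U[\nu]$.

(c) If $U[\nu]\supset\overline U$, then $\partial U[\nu]$ is analytic and $\rho\chi_U+\nu$ is a core of $U[\nu]$.
\endproclaim

{\it\noindent Proof.}
By Borel's lemma there is a smooth $W^0$ near $\partial U$, with zero Cauchy data, such that $e=LW^0-\rho$ vanishes to infinite order on $\partial U$.
If $\partial U$ is analytic, we take $e=0$. Let $e_+$ be equal to $e$ outside $U$ and to $0$ in $U$. This function is smooth.

Since $\partial_n^2W^0=\rho$ on $\partial U$, we can write $W^0=r^2/2$.
Here $r$ is smooth, $r<0$ on the inner side, and $\partial_nr=\sqrt\rho$ on $\partial U$.
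Fix $\eta\in C_0^\infty(U)$ equal to $1$ near $K$.
Fix also a smooth compactly supported vector field $X$ that vanishes near ${\rm supp}\,\eta$ and satisfies $Xr=1$ near $\partial U$.
Let $\varphi_s$ be its flow.

Let $v\in C^{2,1/2}(\overline U)$ be small and vanish on $\partial U$. For $\xi\in\overline U$ put
$$
s=Xv(\xi),\qquad x=\Phi(\xi)=\varphi_{-s}(\xi),\qquad V(x)=v(\xi)-s^2/2.
$$
The map $\Phi$ is a diffeomorphism close to the identity in $C^{1,1/2}$.
We have $V(x)=v(\varphi_s(x))-s^2/2$, and the derivative of this expression in $s$ is $Xv(\xi)-s=0$. Hence
$$
\nabla V(x)=D\varphi_s(x)^T\nabla v(\xi).
\eqno(3.2)
$$
The right hand side is a smooth function of $\xi$ and $\nabla v(\xi)$. Therefore $V\in C^{2,1/2}(\Phi(\overline U))$, and
$$
{\cal N}(v)=(LV+e_+)\circ\Phi
$$
is a smooth function of $\xi,v,\nabla v,\nabla^2v$. Moreover ${\cal N}(0)=0$ and ${\cal N}'(0)=L$.

If $\xi\in\partial U$, then $r(x)=-s$ and $v(\xi)=0$, and (3.2) gives $XV(x)=s$.
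Thus $W^0+V$ and $X(W^0+V)$ vanish at $x$. Since $X$ is transversal,
$$
W^0+V\ \mbox{ has zero Cauchy data on }\Phi(\partial U).
\eqno(3.3)
$$

Set $\nu^\sharp=\nu-L(\eta G\nu)$. This is a smooth function supported in ${\rm supp}\,\nabla\eta$.
The Green function is smooth off the diagonal, so $\|\nu^\sharp\|_{C^{1/2}}\le C\|\nu\|$.
By the inverse function theorem the equation ${\cal N}(v)=-\nu^\sharp$ has a unique small solution.
It depends continuously on $\nu$ and equals $-(1-\eta)G\nu+o(\|\nu\|)$.
By the Schauder theory it is smooth on $\overline U$. Put $\Phi_\nu=\Phi$ and $U[\nu]=\Phi(U)$. Then
$$
L(V-\eta G\nu)=-e_+-\nu\quad\mbox{in }U[\nu].
\eqno(3.4)
$$
On the new boundary $r=-Xv$, so the normal displacement is $-\rho^{-1}\partial_nv+o(\|\nu\|)$. This proves (a).

In case (b) we continue $W$ across $\partial U$ by $W^0$ and take
$$
W_\nu=(W+V-\eta G\nu)\chi_{U[\nu]}.
$$
In case (c) we take
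$$
W_\nu=(W^0\chi_{\R^n\setminus U}+V-\eta G\nu)\chi_{U[\nu]}.
$$
By (3.3) and (3.4) these are potentials of the stated cores.
In both cases $W_\nu$ is smooth up to $\partial U[\nu]$, solves $LW_\nu=\rho>0$ near it and has zero Cauchy data.
A $C^1$ boundary that carries such a $C^2$ solution of an analytic elliptic equation is analytic, by Kinderlehrer-Nirenberg \cite{KN}.

Finally, if $\nu\to0$ in $L^{2n}$, then $V\to0$ in $C^2$ and $G\nu\to0$ in $C^1$. This gives the convergence in (b).
In a fixed collar of $\partial U$ we have $X^2(W^0+V)>0$, so $W_\nu>0$ there by (3.3).
On the rest of $U$ the positivity follows from uniform convergence.

\noindent$\Box$

\section{Proofs of Theorems 2.1, 2.2 and 2.3}

\sub{4.1. Cavities.}

Let $B$ be the unit ball and $\mu_0$ a core of $B$. In the plane $\C\times\{0\}\subset\R^n$ consider the disjoint arcs
$$
\sigma_j(t)=\frac{1+t}2\exp\Big\{i\Big(\frac{2\pi j}M+\pi t\Big)\Big\},\quad0\le t\le1,\quad j=1,\dots,M.
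$$
The arc $\sigma_j$ joins $a_j=\sigma_j(0)$ to $p_j=-2a_j\in\partial B$. Put $P_j=\rho^{-1}\partial_nG\delta_{a_j}$ on $\partial B$.

For $L=\triangle$ and $\rho=1$ this is the Poisson kernel $C|x-a_j|^{-n}$, where $C>0$ does not depend on $j$.
Among $a_1,\dots,a_M$ the point farthest from $p_j$ is $a_j$. Hence
$$
P_j(p_j)<P_i(p_j),\quad i\ne j.
\eqno(4.1)
$$
The same holds for general $L$ and $\rho$, because $b$, $c$, $\rho-1$ are small.
Choose bounded open sets $T_j\supset\sigma_j$ whose closures are disjoint and miss $0$,
such that $P_j<P_i$ on $\overline{T_j}\cap\partial B$ for $i\ne j$.

Let $B_j$ be the closed ball centered at $a_j$ with $\int_{B_j}\rho\,dx=\epsilon$, and set
$$
U_j^0=B[\rho\chi_{B_j}].
$$
By Lemma 3.1, $U_j^0$ is an analytic ball with core $\mu_0+\rho\chi_{B_j}$.
Its boundary is the radial graph of $1+\epsilon P_j+o(\epsilon)$.
Thus its support function on the unit sphere is $h_{U_j^0}=1+\epsilon P_j+o(\epsilon)$.

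We fix $\epsilon$ so small that $B_j\subset T_j$ and, for $i\ne j$,
$$
\overline{T_j}\cap\overline{U_j^0}\subset U_i^0,\qquad h_{U_j^0}(p_j)<h_{U_i^0}(p_j).
\eqno(4.2)
$$
We also require that $\sigma_j$, slightly prolonged within $T_j$, crosses $\partial U_j^0$ exactly once and transversally.
By (4.2) there is $d>0$ such that the compact sets
$$
N_j=\{x\in\overline{T_j}\ :\ {\rm dist}\,(x,U_j^0)\le d\}
$$
satisfy $N_j\subset U_i^0$ for $i\ne j$.

All later changes of the domains are arbitrarily small in the Hausdorff distance.
They preserve the strict inequality in (4.2), so the convex hulls stay pairwise different.

\sub{4.2. Tunnels.}

Remove from $U_j^0\setminus B_j$ a thin tube around the prolonged arc $\sigma_j$, and round off the corners at its two ends.
For every small $\delta>0$ this gives a smooth domain $V_j\subset U_j^0\setminus B_j$ such that
$$
C_j=U_j^0\setminus(B_j\cup V_j)
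$$
lies within distance $\delta$ of the arc.
The domain $V_j$ arises from $U_j^0$ by an isotopy: push the boundary in along the arc and then inflate the tip.
Hence $\overline{V_j}$ is diffeomorphic to a closed ball.

Given $\tau>0$, let ${\cal S}$ be the set of all $(\nu_1,\dots,\nu_M)$ with
$$
0\le\nu_j\le\rho\chi_{N_j},\qquad\int\nu_j\,dx\le\tau.
$$
It is convex and compact for the norm $\|\cdot\|$.
Apply Lemma 3.1 to $U_j^0$ with $K={\rm supp}\,\mu_0\cup B_j\cup\bigcup_{i\ne j}N_i$.
For small $\tau$ and every element of ${\cal S}$ we obtain
$$
U_j=U_j^0\Big[-\sum_{i\ne j}\nu_i\Big]
$$
and a diffeomorphism $\Phi_j$ from $\overline{U_j^0}$ onto $\overline{U_j}$.
Neither depends on $\delta$, and $\Phi_j$ tends to the identity in $C^1$ as $\tau\to0$.

Choose first $\tau$ and then $\delta$ small. Then $T_j\cap U_j\subset N_j$, $\Phi_j(C_j)\subset N_j$ and $\int_{\Phi_j(C_j)}\rho\,dx\le\tau$. Therefore
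$$
(\nu_j)_j\longmapsto\big(\rho\chi_{\Phi_j(C_j)}\big)_j
$$
is a continuous map of ${\cal S}$ into itself. By Schauder's theorem it has a fixed point.
For this fixed point put $E_j=\Phi_j(V_j)$. Each $E_j$ is a smooth domain that contains $0$.

By Lemma 3.1(b), $U_j$ has the core $\mu_0+\rho\chi_{B_j}-\sum_{i\ne j}\nu_i$. Let $W_j$ be its potential.
Since $\rho\chi_{E_j}=\rho\chi_{U_j}-\rho\chi_{B_j}-\nu_j$, we obtain the key identity
$$
\rho\chi_{E_j}=\mu_0-\sum_{i=1}^M\nu_i+LW_j,\qquad W_j=0\ \mbox{ outside }U_j.
\eqno(4.3)
$$
On the right hand side only $LW_j$ depends on $j$.

For $i\ne j$ the map $\Phi_i$ is the identity near $N_j$, so $N_j\subset U_i$.
The set $U_i\setminus E_i$ lies in $N_i$, which is disjoint from $N_j$. Thus $U_j\setminus E_j\subset N_j\subset E_i$, and
$$
U_i\cup U_j=E_i\cup E_j.
\eqno(4.4)
$$
By (4.3) and (4.4), the domains $E_j$ satisfy (2.2) with $w_{ij}=W_i-W_j$.

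\sub{4.3. Proof of Theorem 2.2.}

It remains to make the boundaries analytic. For small $t>0$ put
$$
E_j'=E_j[t\delta_0].
$$
By Hopf's lemma $\partial_nG\delta_0>0$ on $\partial E_j$. Hence (3.1) gives $E_j'\supset\overline{E_j}$.
By Lemma 3.1(c), $E_j'$ is an analytic ball with core $\rho\chi_{E_j}+t\delta_0$. Let $W_j'$ be its potential.
Then (2.2) holds with $D_j=E_j'$ and
$$
w_{ij}=W_i+W_i'-W_j-W_j'.
$$
This function is of class $C^1$ because $Lw_{ij}$ is bounded.

\noindent$\Box$

\sub{4.4. Proof of Theorem 2.1.}

Let $L=\triangle$, $\rho=1$ and $\mu_0=|B|\delta_0$. The potential $W$ of this core is positive in $B$.
The common measure in (4.3) changes sign, and we first replace it by a positive one.

Before choosing $\epsilon$, fix smooth functions $\theta_j$ and $\psi$ on $\R^n$ such that:

$\bullet$ $\sum_j\theta_j=1$, $\theta_j\ge0$, $\theta_j=1$ on $T_j$, and each $\theta_j$ is constant near $0$;

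$\bullet$ $\psi\ge0$, $|\triangle\psi|\le1/4$, $\psi=0$ near the arcs $\sigma_j$, and $\psi>0$ on $\partial B\setminus\bigcup_jT_j$.

\noindent
Carry out the construction above with $\epsilon$, then $\tau$, then $\delta$ sufficiently small.
Two applications of Lemma 3.1(b) show that $W_j\ge0$ and that $W_j-W$ is as small as we please in $C^1(\R^n)$.
Also $\psi=0$ and $\theta_j=1$ near the closure of $U_j\setminus E_j$. Define
$$
Y=\sum_j\theta_jW_j-\psi,\qquad Y_+=\max(Y,0),\qquad\mu=|B|\delta_0-\sum_i\nu_i+\triangle Y_+.
$$

\proclaim{Lemma 4.1.}
We have $Y_+=W_j$ outside $E_j$ for every $j$, and $\mu\ge0$.
\endproclaim

{\it\noindent Proof.}
Near the closure of $U_j\setminus E_j$ we have $Y=W_j\ge0$.
For the first claim it therefore suffices to show that $Y(x)\le0$ when $x\notin U_j$.

Suppose that $x\in T_i$ for some $i$. Then $x\notin U_i$, because $T_i\cap U_i\subset U_j$. Hence $Y(x)=-\psi(x)\le0$.

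Suppose that $x$ lies in no $T_i$. If $x$ lies in no $U_i$, then again $Y(x)=-\psi(x)$.
Otherwise $x$ is close to $\partial B\setminus\bigcup_iT_i$.
There $\psi$ has a fixed positive lower bound and all the $W_i$ are small, so $Y(x)<0$.

We turn to the sign of $\mu$. By (4.3),
$$
\chi_{E_j}-\mu=\triangle(W_j-Y_+).
\eqno(4.5)
$$
Thus $\mu=\chi_{E_j}$ near the closure of $U_j\setminus E_j$. Near $0$ we have $Y>0$ and $\mu=1-\triangle\psi>0$.

On the open set that remains after removing these closures and $0$, we have $\mu=\triangle Y_+$.
A point of this set at which $Y>0$ lies in every $U_j$, so $\triangle W_j=1$ near it for all $j$. Hence at such points
$$
\triangle Y=1-\triangle\psi+\sum_j\big\{2\nabla\theta_j\cdot\nabla(W_j-W)+(W_j-W)\triangle\theta_j\big\}\ge\frac12.
$$
Therefore $Y_+$ is subharmonic on this open set.

\noindent$\Box$

By Lemma 4.1 and (4.5), $\mu$ is a positive measure supported in the compact set $K=\bigcap_j\overline{E_j}$.
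Moreover $\mu'=\mu+t\delta_0$ is a core of each of the analytic balls $E_j'$ of subsection 4.3.

Since $\mu'$ is positive, it can be approximated in the norm $\|\cdot\|$ by measures
$$
\mu_N=m\sum_{l=1}^N\delta_{x_l},\qquad x_l\in K,\quad m=\mu'(K)/N.
$$
Put $D_j=E_j'[\mu_N-\mu']$. By Lemma 3.1(b) these are analytic balls with the common core $\mu_N$.

Let $W''$ be the potential of $\mu_N$ in $D_j$, and let $h$ be integrable and harmonic on $D_j$.
We have $\langle\triangle(\zeta W''),h\rangle=0$ for every $\zeta\in C_0^\infty(D_j)$.
Take the usual cutoffs $\zeta$ that tend to $1$.
Since $W''$ vanishes to second order on $\partial D_j$, the functions $\triangle(\zeta W'')$ stay bounded near the boundary.
Dominated convergence gives (2.1).
The last assertion of the theorem follows by taking for $h$ the fundamental solution with pole outside $D_i\cup D_j$.

\noindent$\Box$

\sub{4.5. Proof of Theorem 2.3.}

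Apply Theorem 2.2 in the variable $y$ with
$$
L=\triangle+\frac12\,y\cdot\nabla-1,\qquad\rho=1.
$$
Take for $O$ a ball about $0$ so small that $x_0+\sqrt{T-T_0}\,\overline O\subset\Omega$.
Write $y=(x-x_0)/\sqrt{t-T_0}$ and set
$$
Q_j=\{(x,t)\ :\ T_0<t<T,\ y\in D_j\}.
$$
Let $z=-(t-T_0)w_{ij}(y)$ for $t>T_0$ and $z=0$ for $t\le T_0$. Then
$$
z_t-\triangle z=\chi_{Q_i}-\chi_{Q_j},
$$
and $z$ vanishes near the lateral boundary and at $t=0$. Hence $u_i-u_j=z$, which proves (ii).

For $\omega\in S^{n-1}$ and small $c>0$ we have
$$
\sup_{(x,t)\in Q_j}(c\,x\cdot\omega-t)=c\,x_0\cdot\omega-T_0+\frac{c^2}4\,h_{D_j}(\omega)^2.
$$
The support functions $h_{D_j}$ are positive and pairwise different. So the convex hulls of the $Q_j$ are pairwise different.

\noindent$\Box$

\section{Proof of Theorem 2.4}

We follow the plan of Section 4, with Beltrami coefficients in place of measures.
The passage from conductivities to Beltrami equations is the one used by Astala-P\"aiv\"arinta \cite{AP}.

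\sub{5.1. Reduction to a symmetry statement.}

Identify $\R^2$ with $\C$ and put $\kappa=(k-1)/(k+1)$. We use the following standard facts \cite{AB,AIM}.

Let $\mu$ have compact support and $\|\mu\|_\infty<1$.
There is a unique quasiconformal homeomorphism $G[\mu]$ of $\C$ with Beltrami coefficient $\overline\partial G/\partial G=\mu$
and $G[\mu](w)=w+O(1/w)$ at infinity. It depends holomorphically on $\mu$, and it is odd if $\mu$ is even.
For coefficients that are supported in a fixed disc and bounded by a fixed number less than $1$, there is $\beta>0$ such that
$$
\sup|G[\mu]-G[\mu']|\le C\|\mu-\mu'\|_{L^1}^\beta.
\eqno(5.1)
$$
If $E$ is a smooth Jordan domain, then $G[\kappa\chi_E]$ is bi-Lipschitz \cite{MOV}.
By the regularity theory for transmission problems it is smooth up to $\partial E$ from both sides.
So it maps $E$ onto a smooth Jordan domain.

\proclaim{Proposition 5.1.}
There is a smooth Jordan domain $E\ne-E$ such that $G[\kappa\chi_E]$ is odd near infinity.
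\endproclaim

We first deduce Theorem 2.4. Let $F_1$, $F_2$ be the inverses of $G[\kappa\chi_E]$, $G[\kappa\chi_{-E}]$.
Near infinity both equal one function $F(z)=z+O(1/z)$.
Put $D_1^*=F_1^{-1}(E)$ and $D_2^*=F_2^{-1}(-E)$. Then
$$
\overline\partial F_j=-\kappa\chi_{D_j^*}\overline{\partial F_j},
$$
so ${\rm Re}\,F_j$ solves the conductivity equation with inclusion $D_j^*$.

We have $D_1^*\ne D_2^*$. Otherwise $H=F_1-F_2$ would be compactly supported with $|\overline\partial H|\le|\kappa||\partial H|$.
Since $\|\overline\partial H\|_{L^2}=\|\partial H\|_{L^2}$, this would give $H=0$ and $E=-E$.

Let $u_0$ be the harmonic extension of $f$. Choose a disc $B'\Subset\Omega$ with center $x_0$ in which
$u_0=u_0(x_0)+{\rm Re}\,F_0$, where $F_0$ is univalent near $\overline{B'}$ and $F_0(x_0)=0$.
Let $B''$ be the concentric disc of half the radius.

For bounded holomorphic $\psi$ on $B'$ close to $F_0$, and for small $\delta>0$, the function
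$$
q=\delta F(\psi/\delta)-\psi
$$
is holomorphic in the annulus $B'\setminus\overline{B''}$. Its size and its Lipschitz constant in $\psi$ are $O(\delta^2)$.
Write $q=q_++q_-$, where $q_+$ is holomorphic in $B'$, and $q_-$ is holomorphic outside $\overline{B''}$ and vanishes at infinity.

Let $v$ be the harmonic function in $\Omega$ with boundary values ${\rm Re}\,q_-$.
Write $v={\rm Re}\,H$ in $B'$, with $H$ holomorphic and $H(x_0)$ real.
For small $\delta$ the contraction principle gives a solution of
$$
\psi=F_0-q_+-H,
$$
and $\psi$ is univalent near $\overline{B''}$. Define
$$
u_j=u_0(x_0)+{\rm Re}\,\delta F_j(\psi/\delta)\ \mbox{ in }B',\qquad
u_j=u_0+{\rm Re}\,q_--v\ \mbox{ in }\Omega\setminus\overline{B''}.
$$
The two formulae agree in the annulus.
By conformal invariance $u_j$ solves the problem in Theorem 2.4 with $D_j=\psi^{-1}(\delta D_j^*)\Subset B''$.
We have $D_1\ne D_2$, and $u_1=u_2$ outside $B''$. It remains to prove Proposition 5.1.

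\sub{5.2. Moving the boundary of an ellipse.}

Let $B$ be the unit disc, $Aw=w-\kappa\overline w$ and $U^0=A(B)$. For real $\lambda$ the map
$$
J_\lambda(\zeta)=\zeta-\kappa e^{i\lambda}/\zeta
$$
is univalent in $|\zeta|>\sqrt{|\kappa|}$, and $J_0=A$ on $\partial B$.
Fix $r\in\,]\sqrt{|\kappa|},1[$. Let $S\subset U^0$ be the closed region bounded by the ellipse $J_0(\{|\zeta|=r\})$.

Let $g_0$ equal $J_0^{-1}$ outside $S$ and the inverse of $\zeta-\kappa\overline\zeta/r^2$ on $S$. For small $\lambda$ put
$$
g_\lambda=g_0+\chi\,(J_\lambda^{-1}-J_0^{-1}),
$$
where $\chi$ is an even smooth function that equals $1$ outside $S$ and vanishes near the focal segment.
Then $g_\lambda=G[\mu_\lambda]$, where $\mu_\lambda$ is even, is supported in $S$ and depends smoothly on $\lambda$ in $L^\infty$.

Let $\nu$ vanish on $S$ and satisfy $|\nu|\le|\kappa|$. We consider the equation
$$
Z=g(AP)\ \mbox{ on }\partial B,\qquad g=G[\mu_\lambda+\nu].
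\eqno(5.2)
$$
The unknowns are $\lambda\in\R$ and holomorphic functions $P,Z\in C^{1,1/2}(\overline B)$ with $Z(0)=0$ and $Z'(0)\in\R$.
The equation is smooth in the unknowns as long as $AP(\partial B)$ avoids $S\cup{\rm supp}\,\nu$.
For $\nu=0$ it has the solution $(P,Z,\lambda)=(\zeta,\zeta,0)$.

\proclaim{Lemma 5.2.}
The linearization of (5.2) at this solution is an isomorphism onto $C^{1,1/2}(\partial B)$.
\endproclaim

{\it\noindent Proof.}
After multiplication by $J_0'$ the linearized equation reads
$$
(1+\kappa\zeta^{-2})\dot Z-i\kappa\dot\lambda\zeta^{-1}-A\dot P=\phi.
$$
Apply the map $w\mapsto w+\kappa\overline w$, which sends $A\dot P$ to $(1-\kappa^2)\dot P$.
The non negative Fourier modes then determine $\dot P$ in terms of the other unknowns.
With $\dot Z=\sum_{m\ge1}Z_m\zeta^m$, the negative modes prescribe the quantities
$$
2Z_1+\kappa\overline{Z_3}-i\dot\lambda,\qquad Z_m+\kappa Z_{m+2}\quad(m\ge2).
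$$
Let $\Pi$ be the projection on the modes $m\ge2$, which is bounded on $C^{1,1/2}$.
On its range the operator $\Pi(1+\kappa\zeta^{-2})$ has the inverse $\Pi(1+\kappa\zeta^{-2})^{-1}$.
So the second group determines $\Pi\dot Z$. The first quantity then determines the real numbers $Z_1$ and $\dot\lambda$.

\noindent$\Box$

Suppose that $(P,Z,\lambda)$ is a solution close to $(\zeta,\zeta,0)$, and that $S\cup{\rm supp}\,\nu$ is a compact subset of $U=AP(B)$.
Then $P$ and $Z$ are univalent. The identity $\kappa\overline P=P-g^{-1}(Z)$ on $\partial B$ and the reflection principle show that $\partial U$ is analytic.

Define $\Psi=g^{-1}\circ Z\circ(AP)^{-1}$ on $U$, and let $\Psi$ be the identity outside $U$.
By (5.2) this is a quasiconformal homeomorphism of $\C$. The Beltrami coefficient of $g\circ\Psi$ is $\kappa\chi_U$.

Let $K\subset B$ be a measurable set such that $K'=g^{-1}Z(K)$ avoids $S\cup{\rm supp}\,\nu$.
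Let $\nu_K$ be the Beltrami coefficient of $\Psi^{-1}$ on $K'$, and zero elsewhere.
Since $g$ is conformal near $K'$, we have $|\nu_K|=|\kappa|\chi_{K'}$.
Comparing Beltrami coefficients on and off $\Psi^{-1}(K')=AP(K)$, we obtain
$$
G[\mu_\lambda+\nu+\nu_K]\circ\Psi=G[\kappa\chi_E],\qquad E=AP(B\setminus K).
\eqno(5.3)
$$
If $\nu(w)=\nu_K(-w)$, then the coefficient on the left is even, and $G[\kappa\chi_E]$ is odd outside $U$.
We shall solve this equation for $\nu$, with $K$ made of a cavity and a tunnel.

\sub{5.3. The cavity.}

Fix $\zeta_0\in\,]r,1[$ and put $a=J_0(\zeta_0)$. Let $K_1$ be the closed disc of small radius $\eta$ about $\zeta_0$.
Let $\nu^0(w)$ be $\nu_{K_1}(-w)$, computed from the solution for $\nu=0$.
Given $\sigma>0$, let ${\cal S}_1$ be the convex set of all $\nu$ with
$$
|\nu|\le|\kappa|,\qquad{\rm supp}\,\nu\subset\{|w+a|\le3\eta\},\qquad\|\nu-\nu^0\|_{L^1}\le\sigma\eta^2.
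$$
Since $|J_0'|<2$ for $|\zeta|>r$, the function $\nu^0$ is supported in $\{|w+a|\le2\eta\}$.
In this subsection $o(1)$ tends to zero as $\sigma,\eta\to0$, uniformly for $\nu\in{\cal S}_1$.

Write $G[\mu_0+\nu]=G[\widetilde\nu]\circ g_0$. For $\nu=\nu^0$ we have $\widetilde\nu=-\kappa\chi_{-K_1}$,
and $G[\widetilde\nu](z)=z-\kappa\eta^2/(z+\zeta_0)$ outside $-K_1$.
Dilate by $1/\eta$ about $-\zeta_0$ and apply (5.1) and the Schwarz lemma at infinity. For $\nu\in{\cal S}_1$ this gives
$$
G[\mu_0+\nu]=g_0-\frac{\kappa\eta^2}{g_0+\zeta_0}+o(1)\eta^2
$$
outside any fixed neighbourhood of $-a$.

By Lemma 5.2 and the implicit function theorem, (5.2) has a solution
$$
(P,Z,\lambda)=(\zeta,\zeta,0)+\eta^2\{(\dot P,\dot Z,\dot\lambda)+o(1)\},
\eqno(5.4)
$$
and the linearization at this solution has a uniformly bounded inverse. The leading term satisfies
$$
\dot Z=g_0'(A\zeta)\,A\dot P+\dot\lambda\,\partial_\lambda g_\lambda(A\zeta)\big|_{\lambda=0}-\frac\kappa{\zeta+\zeta_0}
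\quad\mbox{on }\partial B.
\eqno(5.5)
$$
Hence $\partial U$ is a normal graph over $\partial U^0$. Its height at $A\zeta$ is $\eta^2\{h(\zeta)+o(1)\}$,
where $h$ is the normal component of $A\dot P$.

We claim that $h$ is not even. Suppose that it is, and denote even parts by a superscript $e$.
The normal is odd, so $A\dot P^e$ is tangent to $\partial U^0$.
Since $g_0(A\zeta)=\zeta$ on $\partial B$, it follows that $g_0'(A\zeta)\,A\dot P^e=\dot P^e$.
The term with $\dot\lambda$ in (5.5) is odd.
Thus the even part of $\kappa/(\zeta+\zeta_0)$ equals $\dot P^e-\dot Z^e$ on $\partial B$, and extends holomorphically to $B$.
This is impossible, because it has poles at $\pm\zeta_0$.

Near the cavity, $g$, $P$, $Z$ differ from $g_0$, $\zeta$, $\zeta$ by $O(\eta^2)$ in $C^1$. Therefore
$$
\|\nu_{K_1}(-\,\cdot\,)-\nu^0\|_{L^1}=O(\eta^3),\qquad
{\rm supp}\,\nu_{K_1}\subset\{|w-a|\le2\eta+O(\eta^2)\}.
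\eqno(5.6)
$$

\sub{5.4. The tunnel and the proof of Proposition 5.1.}

Choose $\zeta_1\in\partial B$ with $h(\zeta_1)<h(-\zeta_1)$.
Join $\zeta_0$ to $\zeta_1$ by a smooth arc $\ell$ along which $|\zeta|$ has positive derivative. Then $\ell\cap(-\ell)=\emptyset$.
Let $N_0$ be a compact neighbourhood of $J_0(\ell)$ that avoids $S$ and $-N_0$.
We take it so thin that $h(\zeta)<h(-\zeta)$ whenever $\zeta\in\partial B$ and $A\zeta\in N_0$.

Let $U^*$ be the domain bounded by the normal graph of height $\eta^2\{h(\zeta)+h(-\zeta)\}/2$, and put $N=N_0\cap\overline{U^*}$.
Fix first $\sigma$ and then $\eta$ so small that, for some $c>0$ and all $\nu\in{\cal S}_1$:

$\bullet$ $N_0\cap U$ lies in $U^*$, at distance at least $c\eta^2$ from $\partial U^*$;

$\bullet$ $-N$ lies in $U$, at distance at least $c\eta^2$ from $\partial U$;

$\bullet$ $g^{-1}Z(\ell)$ and the disc $\{|w-a|\le3\eta\}$ lie in a fixed compact subset of the interior of $N_0$;

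$\bullet$ in (5.6) the norm is at most $\sigma\eta^2/2$ and the radius is at most $5\eta/2$.

\noindent
The first two properties follow from the formula for the height of $\partial U$.

Given $\tau>0$, let ${\cal S}_2$ be the set of all $\nu_2$ with $|\nu_2|\le|\kappa|\chi_{-N}$ and $\|\nu_2\|_{L^1}\le\tau$.
Let ${\cal S}$ be the set of pairs $(\nu_1,\nu_2)\in{\cal S}_1\times{\cal S}_2$ with $|\nu_1+\nu_2|\le|\kappa|$.
It is a non empty closed convex subset of $L^1\times L^1$.

Put $\nu=\nu_1+\nu_2$. The map $G[\mu_\lambda+\nu]$ is holomorphic within distance $c\eta^2$ of the curve $\partial U$ that belongs to $\nu_1$.
By (5.1) and Cauchy's estimates, its difference from $G[\mu_\lambda+\nu_1]$ tends to zero near this curve as $\tau\to0$,
together with the derivatives in $w$ and $\lambda$. The convergence is uniform on ${\cal S}$.

Hence for small $\tau$ the implicit function theorem gives a unique solution of (5.2) near the solution (5.4) for $\nu_1$.
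It depends continuously on $(\nu_1,\nu_2)$, and its distance from (5.4) tends to zero uniformly with $\tau$.
We fix $\tau$ so small that the four properties above persist with smaller margins.

As in subsection 4.2, drill a tunnel of width $\delta$ along $\ell$. This gives a smooth Jordan domain $V\subset B\setminus K_1$.
Put $K_2=B\setminus(K_1\cup V)$. For small $\delta$ the set $g^{-1}Z(K_2)$ lies in $N_0\cap U\subset N$ and has area at most $\tau$.
It is disjoint from $g^{-1}Z(K_1)$. Therefore
$$
(\nu_1,\nu_2)\longmapsto\big(\nu_{K_1}(-\,\cdot\,),\ \nu_{K_2}(-\,\cdot\,)\big)
$$
maps ${\cal S}$ into itself.

The maps $g$ form a normal family and are conformal in the interior of $N_0$. The functions $P$, $Z$ are bounded in $C^{1,1/2}$.
Uniform convergence of $g$ and convergence of $P$, $Z$ in $C^1$ imply convergence of $\nu_{K_1}$, $\nu_{K_2}$ almost everywhere.
So our map is continuous and has a relatively compact image in $L^1\times L^1$. By Schauder's theorem it has a fixed point.

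For this fixed point and $K=K_1\cup K_2$ we have $\nu(w)=\nu_K(-w)$.
By (5.3), $G[\kappa\chi_E]$ is odd outside $U$, where $E=AP(V)$ is a smooth Jordan domain.
Finally, $AP(\zeta_0)\notin E$. On the other hand $-AP(\zeta_0)\in E$, because $P$ is close to the identity and $-\zeta_0\notin\ell$.
Hence $E\ne-E$. This proves Proposition 5.1 and Theorem 2.4.

\noindent$\Box$

\end{document}
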